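\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
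\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ab}{|\cdot|}

\begin{document}
\title[The Kottwitz conjecture at discrete parameters]{The Kottwitz conjecture for unitary groups at discrete parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kottwitz conjecture, with its Weil group action, for all discrete $L$-parameters of all $p$-adic unitary groups and for all cocharacters. In signature $(1,n-1)$ we prove more. The derived multiplicity space of a pair of discrete series representations is concentrated in the middle degree, and it is the predicted summand of the parameter, monodromy operator included.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

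The cohomology of a basic Rapoport--Zink tower, or of a tower of local shtukas, carries commuting actions of two $p$-adic groups and of a Weil group. Kottwitz predicted how discrete $L$-packets occur in it \cite{Rap}. Towers of EL type are treated in \cite{HT}, \cite{Far04} and \cite{Shin}. For the Lubin--Tate tower, Boyer \cite{Boy} computed each cohomology group, and Dat \cite{Dat} showed that the derived isotypic part of a discrete series representation realizes its whole parameter.

For unitary groups, Nguyen \cite{Ng} proved the conjecture in signature $(1,n-1)$, for $n$ odd and the extension $\Q_{p^2}/\Q_p$. The condition on the signature was removed in \cite{BMN} and \cite{BMHN}, and concentration in the middle degree was studied in \cite{Han}. Peng \cite{Peng} treated all $n$ and all unramified extensions of $\Q_p$ with $p$ odd, up to a relabelling of the packet. All these results assume that the parameter is \emph{cuspidal}, that is, discrete and trivial on $\mathrm{SL}_2$. This excludes all non-cuspidal discrete series, and many supercuspidal representations as well. For a general discrete parameter, Hansen, Kaletha and Weinstein \cite{HKW} proved the conjecture for the alternating sum of the cohomology, without the action of the Weil group.

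Here we treat all discrete parameters. Let $E/F$ be any quadratic extension of $p$-adic fields, let $n\ge1$, and fix $\Lambda=\overline\Q_\ell\simeq\mathbb C$ with $\ell\ne p$. Let $G$ be the unitary group of an $n$-dimensional hermitian space, $\mu$ a conjugacy class of cocharacters with reflex field $E_\mu$, and $J$ the pure inner form given by the basic element of $B(G,\mu)$. We use the same letter for a group and for its $F$-points. As in \cite{Ng}, $r_\mu$ is the representation of $\widehat G\rtimes W_{E_\mu}$ dual to the one of highest weight $\mu$. Let $(\mathrm{Sht}_K)_{K\subset G}$ be the tower of local shtukas and $\mathrm{IC}_\mu$ its Satake sheaf. For irreducible representations $\pi$ of $G$ and $\rho$ of $J$, put
\[
R\Gamma_\mu[\rho]=\varinjlim_K\RHom_J\big(R\Gamma_c(\mathrm{Sht}_K,\mathrm{IC}_\mu),\rho\big),
\qquad
\sigma^i_\mu(\pi,\rho)=\Ext^i_G\big(\pi,R\Gamma_\mu[\rho]\big).
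\]
The $\sigma^i_\mu(\pi,\rho)$ are finite-dimensional $\ell$-adic representations of $W_{E_\mu}$. Signature $(1,n-1)$ means $\mu=(1,0,\dots,0)$. In that case $\mathrm{IC}_\mu=\Lambda[n-1](\frac{n-1}2)$, so that $i=0$ is the middle degree.

A discrete parameter $\varphi$ restricts over $E$ to a sum $\varphi_1\oplus\dots\oplus\varphi_r$ of distinct irreducible representations of $W_E\times\mathrm{SL}_2$, which we also view as $\ell$-adic representations of $W_E$. Its centralizer is $S_\varphi=\{\pm1\}^r$. Let $\tau_j$ be the character by which $S_\varphi$ acts on $\varphi_j$. The endoscopic classification attaches a character $\tau_\pi$ of $S_\varphi$ to each member $\pi$ of the packets $\Pi_\varphi(G)$ and $\Pi_\varphi(J)$.

\begin{conj}[Kottwitz]
Let $\varphi$ be discrete and $\rho\in\Pi_\varphi(J)$. In the Grothendieck group of $G\times W_{E_\mu}$, modulo representations induced from proper parabolic subgroups of $G$,
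\[
\big[R\Gamma_\mu[\rho]\big]=\sum_{\pi\in\Pi_\varphi(G)}\pi\boxtimes\Hom_{S_\varphi}(\tau_\pi\tau_\rho,r_\mu\circ\varphi).
\]
\end{conj}

Our main result is a degree-by-degree form of this statement in the signature of \cite{Ng}. It is the unitary counterpart of Dat's theorem for discrete series.

\begin{thmA}
Let $\mu=(1,0,\dots,0)$, let $\varphi$ be any discrete parameter, and let $\rho\in\Pi_\varphi(J)$. Let $\pi$ be an irreducible tempered representation of $G$. Then $\sigma^i_\mu(\pi,\rho)=0$ unless
\begin{enumerate}
\item[i)] $i=0$,
\item[ii)] $\pi\in\Pi_\varphi(G)$, and
\item[iii)] $\tau_\pi\tau_\rho=\tau_j$ for some $j$.
\end{enumerate}
When these conditions hold, there is an isomorphism of $\ell$-adic representations of $W_E$, with no semisimplification,
\[
\sigma^0_\mu(\pi,\rho)\simeq\Hom_{S_\varphi}(\tau_j,r_\mu\circ\varphi)=\varphi_j^\vee .
\]
\end{thmA}

\begin{thmB}
The conjecture holds for all $E/F$, $n$, $\mu$ and all discrete $\varphi$. For $\pi\in\Pi_\varphi(G)$ and $\rho\in\Pi_\varphi(J)$ one has, in the Grothendieck group of $W_{E_\mu}$,
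\[
\sum_i(-1)^i\sigma^i_\mu(\pi,\rho)=\Hom_{S_\varphi}(\tau_\pi\tau_\rho,r_\mu\circ\varphi).
\]
\end{thmB}

\begin{rem}
\begin{itemize}
\item If $\pi$ and $\rho$ are supercuspidal, then $\sigma^i_\mu(\pi,\rho)$ is an ordinary multiplicity space in a single cohomology group. In \S\ref{ss:GU} we pass to the PEL towers of \cite{Ng}. Theorem A of that paper is the case where $E/F=\Q_{p^2}/\Q_p$, $n$ is odd and $\varphi$ is cuspidal.
\item Concentration in degree $0$ is false for general $\mu$; see \S\ref{ss:ex}. Outside signature $(1,n-1)$ and its dual, we do not determine the individual groups $\sigma^i_\mu$ for non-cuspidal $\varphi$.
\item Like \cite{Ng}, we rely on the endoscopic classification \cite{Mok}, \cite{KMSW}, whose status is recalled in \cite[\S1.3]{DHKZ}. We also use its compatibility with the Fargues--Scholze parameters \cite{DHKZ} (see also \cite{ShWu}), and the results of \cite{HHS}.
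\end{itemize}
\end{rem}

The proof takes place on the stack of $G$-bundles on the Fargues--Fontaine curve. For cuspidal $\varphi$, the group $\widehat S_\varphi$ acts on the packet through the spectral action, and one compares this action with \cite{HKW}. This is the method of \cite{Ham1}, \cite{BMHN} and \cite{Peng}. For discrete $\varphi$ the Hecke operators do not preserve the packet, and three further arguments are needed.

First, we extend each $\pi$ in the packet to a sheaf $\cF_\pi$ whose constant terms satisfy Casselman's inequalities. We do so by applying high powers of a line bundle on the stack of parameters. The sum of the $\cF_\pi$ turns out to have the Hecke property predicted by Fargues \cite{Far16}. The construction is analogous to weighted cohomology \cite{GHM}; weight conditions on the spectral side are studied in \cite{BMK}.

Second, we show that monodromy is maximal on these sheaves. We start with parameters whose Jordan blocks are consecutive, where Dat's theorem applies, and descend by Jacquet functors.

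Third, \cite{HKW} only sees the dimensions of the $\varphi_j$. To identify the labels, we lengthen some Jordan blocks until the dimensions differ, and descend again. Changing Jordan blocks by Jacquet functors is a technique of M\oe glin.

\section{Geometric data}

Class field theory is normalized so that $\ab$ corresponds to $\Lambda(1)$. Thus the monodromy operator $N$ of a Weil--Deligne representation maps the $\xi$-isotypic part to the $\xi\ab$-isotypic part. Let $c$ be the conjugation of $E/F$. For a representation $\eta$ of $W_E$ put $\eta^*=(\eta^c)^\vee$, and define $e(\eta)\in\mathbb R$ by $|\det\eta|=\ab^{e(\eta)}$. The \emph{exponent} of an irreducible $\xi$ is $e(\xi)/\dim\xi$. We identify a parameter of a unitary group with its restriction to $E$ \cite[Theorem 8.1]{GGP}.

\subsection{Sheaves on the stack of hermitian bundles, after \cite{FS}}

Let $\Bun_n$ be the stack of bundles under the quasi-split unitary group $U_n$. A point $b$ is a hermitian vector bundle $\cE_b$ of rank $n$ on the curve attached to $E$. There are two basic points, and their groups are the two pure inner forms of $U_n$. In general
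\[
G_b=\GL_{m_1}(D_1)\times\dots\times\GL_{m_t}(D_t)\times U',
\]
where the division algebras $D_i$ correspond to the positive slopes $s_1>\dots>s_t$ of $\cE_b$, and $U'$ is a unitary group. Let $\cU_m$ be the open substack on which all subbundles have degree $\le m$. It has finitely many points.

We use the six operations with coefficients in $\Lambda$ from \cite{Sch}, as in \cite{HHS}. On $\Bun_n$ they give the category $D_{\rm lis}$ of \cite{FS}. Let $\D$ be Verdier duality. Let $\delta_b$ be the modulus character of the Harder--Narasimhan parabolic, transferred to $G_b$. The \emph{normalized stalk} of a sheaf $A$ is $A_b=\delta_b^{-1/2}\otimes i_b^*A$. We write $A^\circ$ for the restriction of $A$ to the basic locus, and $i_!$, $i_*$ for the extensions from that locus.

\begin{thm}[{\cite[Theorem 1.0.3]{HKW}, \cite[\S1.3]{DHKZ}}]\label{t:compat}
The Fargues--Scholze parameter $(\eta_1,\dots,\eta_t,\lambda')$ of an irreducible representation of $G_b$ is the semisimplification of its classical parameter.
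\end{thm}

We say that such a representation \emph{lies over} $\lambda=\lambda'\oplus\bigoplus(\eta_i\oplus\eta_i^*)$. Let $\cC_\lambda$ be the category of universally locally acyclic (ULA) sheaves $A$ such that all constituents of all $A_b$ lie over $\lambda$. By \cite[IX.7.2]{FS} and \cite[Appendix A]{HL}, every ULA sheaf is canonically a direct sum of objects of the various $\cC_\lambda$, and the Hecke operators $T_V$ preserve $\cC_\lambda$. Objects of $\cC_\lambda$ have stalks of finite length, since $L$-packets are finite. The same remarks apply to Levi subgroups.

Let $A,B\in\cC_\lambda$. The dualizing complex of the stratum $b$ is a shift of $\delta_b$ \cite{HI}. By excision, $\RHom_{\cU_m}(A,B)$ has a finite filtration whose graded pieces are $\RHom(A^\circ,B^\circ)$ and shifts of
\begin{equation}\label{e:excision}
\RHom_{G_b}\big(A_b,(\D B)_b^\vee\big),\qquad b\in\cU_m\text{ non-basic}.
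\end{equation}

The link with shtukas is the $W_{E_\mu}$-equivariant isomorphism
\begin{equation}\label{e:sht}
R\Gamma_\mu[\rho]\simeq(T_{r_\mu}i_*\rho)^\circ
\end{equation}
of \cite[IX.3]{FS} and \cite[\S6.4]{HKW}. We write $T$ for the Hecke operator of the standard representation of $\GL_n\times W_E$. The operator $T^\vee$ of the dual representation is the same functor, with the action of $W_E$ conjugated by $c$.

\subsection{The spectral action}\label{ss:spec}

Let $\mathfrak m$ be the maximal ideal defined by $\lambda$ in the ring of functions on the stack of parameters. Let $R$ be the completion of that ring at $\mathfrak m$, and let $X$ be the base change of the stack to $R$. It is the quotient of a noetherian affine scheme by $\GL_n$. Every vector bundle on $X$ is a summand of one attached to a representation of $\GL_n$.

For $A,B\in\cC_\lambda$, the space $\Hom(A,B)$ is the limit of the finite-dimensional spaces $\Hom_{\cU_m}(A,B)$, on which $\mathfrak m$ is nilpotent. So it is an $R$-module. Hecke operators are $R$-linear, since $(T_VA)|_{\cU_m}$ depends only on some $A|_{\cU_{m'}}$. Hence the spectral action \cite[X.1]{FS} extends to a monoidal action of the vector bundles on $X$ on the homotopy category of $\cC_\lambda$, by exact functors. The bundle attached to $V$, with its universal Weil action, acts as $T_V$.

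Let $\cV$ be the standard bundle and $(u,N)$ its Weil--Deligne representation. Choose a power $w_0$ of a Frobenius element such that $u(w_0)$ commutes with $u(W_E)$. By Hensel's lemma, $\cV$ splits according to the eigenvalues of $u(w_0)$ modulo $\mathfrak m$. On each summand, $u(w_0)$ is a scalar times a topologically unipotent operator $v$. The representation $w\mapsto u(w)v^{-\deg w/\deg w_0}$ is semisimple, so
\[
\cV=\bigoplus_\xi\xi\otimes\cM_\xi,\qquad N:\cM_\xi\to\cM_{\xi\ab}.
\]
Here $\xi$ runs over the constituents of $\lambda$, and the rank of $\cM_\xi$ is the multiplicity of $\xi$. On the stalk cohomology of $TA$, this is the isotypic decomposition of the Frobenius semisimplification. The same construction for any $V$ shows that the Weil group acts on the stalks of $T_VA$ through constituents of $V\circ\lambda$.

\begin{lem}\label{l:det}
A map $\alpha$ between vector bundles of the same rank on $X$ acts invertibly on $A$ if and only if $\det\alpha$ does. A product of sections of line bundles acts invertibly on $A$ if and only if each factor does.
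\end{lem}

\begin{proof}
The tensor product is symmetric, so a map that is invertible on $A$ is invertible on every translate of $A$ by a vector bundle. If $\alpha$ is invertible on $A$, then so are its tensor powers and their summand $\det\alpha$. The adjugate gives the converse. The second assertion follows by writing the product in both orders.
\end{proof}

\subsection{Constant terms, after \cite{HHS}}

For $1\le k\le n/2$, let $P\subset U_n$ be the stabilizer of an isotropic $k$-plane. Its Levi quotient is $M=\Res_{E/F}\GL_k\times U_{n-2k}$, and $\delta_P=|\det|_E^{n-k}$. The stack $\Bun_P$ classifies isotropic subbundles $\cW\subset\cE$ of rank $k$. It has maps $\mathfrak p$ to $\Bun_n$ and $\mathfrak q$ to $\Bun_M$, the latter given by $(\cW,\cW^\perp/\cW)$. The constant term functor is
\[
\CT_k(A)=\delta_P^{1/2}\otimes\mathfrak q_!\mathfrak p^*A\,[\dim\Bun_P].
\]

\begin{thm}[{\cite{HI}, \cite[Theorem 1.2.1 and \S2.1]{HHS}}]\label{t:HHS}
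The map $\mathfrak q$ is cohomologically smooth, and its dualizing complex is a shift of $\delta_P$. The functor $\CT_k$ preserves ULA sheaves. Verdier duality exchanges the constant terms along $P$ and along the opposite parabolic.
\end{thm}

A \emph{type} of $\lambda$ is a non-zero semisimple $\eta$ such that $\lambda=\eta\oplus\lambda'\oplus\eta^*$ for some $\lambda'$. For $A\in\cC_\lambda$ and $k=\dim\eta$, let $\CT^d_\eta(A)$ be the summand of $\CT_k(A)$ with parameter $(\eta,\lambda')$, restricted to the locus $\deg\cW=d$. The opposite parabolic is conjugate to $P$ by an element that replaces $\cW$ by its conjugate dual. Therefore
\begin{equation}\label{e:dual}
\CT^d_\eta(A)=0\iff\CT^{-d}_{\eta^c}(\D A)=0.
\end{equation}

\begin{lem}\label{l:stalk}
Let $\cW\subset\cE_b$ be an isotropic direct summand of rank $k$ whose slopes are all $\ge$ those of $\cE_b/\cW$. Let $Q\subset G_b$ be its stabilizer and $b'=(\cW,\cW^\perp/\cW)$. Then $\CT_k(A)_{b'}$ is a shift of the normalized Jacquet module of $A_b$ along $Q$.
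\end{lem}

\begin{proof}
Up to shift, $\CT_k(A)$ is $\delta_P^{-1/2}$ times the homology of $\mathfrak p^*A$ along $\mathfrak q$. The unipotent radical of $P$, twisted by $b'$, has slopes $\ge0$. So the fibre of $\mathfrak q$ at $b'$ is the classifying stack of an extension of the unipotent radical of $Q$ by positive Banach--Colmez spaces. Its homology is the module of coinvariants. Finally $\delta_P\delta_{b'}=\delta_Q\delta_b$, since both are the modulus character of the stabilizer of $\cW$ and of the Harder--Narasimhan filtration.
\end{proof}

On $\widehat M\times W_E$ the standard representation splits as $V_+\oplus V_0\oplus V_-$, and the parameter $(\eta,\lambda')$ acts on the three summands by $\eta$, $\lambda'$ and $\eta^*$. For $\nu=(j_1,j_0,j_2)$ put $V_\nu=\bigwedge^{j_1}V_+\otimes\bigwedge^{j_0}V_0\otimes\bigwedge^{j_2}V_-$. The next proposition is of a known kind; compare \cite[IX.7.2]{FS} and \cite[Theorem 6.1]{Ham2}. We prove the form that we need.

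\begin{prop}\label{p:filt}
Let $V$ be the $j$-th exterior power of the standard representation. Then $\CT^d_\eta(T_VA)$ has a finite $W_E$-equivariant filtration whose graded pieces are shifts of
\[
T_{V_\nu}\CT_\eta^{d-j_1+j_2}(A),\qquad j_1+j_0+j_2=j.
\]
For $j=1$, the piece $T_{V_+}\CT^{d-1}_\eta(A)$ is the subobject and the piece $T_{V_-}\CT^{d+1}_\eta(A)$ is the quotient.
\end{prop}

\begin{proof}
The Hecke correspondence is a Grassmannian bundle of dimension $g=j(n-j)$. Its fibre at $(\cE,x)$ consists of the modifications $\cE'$ given by a subspace of codimension $j$ of $\cE_x$. The functor $T_V$ integrates $A(\cE')[g](g/2)$ over this fibre.

Pull back to $\Bun_P$, and stratify by the position of the subspace relative to $\cW_x\subset\cW^\perp_x$. The strata are indexed by the triples $\nu$. On the stratum $\nu$, the saturation $\cW'$ of $\cW$ in $\cE'$ is a subbundle of degree $\deg\cW-j_1+j_2$, and the two $M$-bundles differ by a modification of type $\nu$. The stratum maps in two ways to $\Bun_P\times_{\Bun_M}\mathrm{Hck}_{M,\nu}$, by remembering either $\cW\subset\cE$ or $\cW'\subset\cE'$. These maps are iterated affine bundles. Their ranks $a$ and $a'$ count the roots in the unipotent radical of $P$ on which $\nu$ takes the values $1$ and $-1$. Thus $g-a-a'$ is the relative dimension of $\mathrm{Hck}_{M,\nu}$, and $a-a'=(n-k)(j_1-j_2)$.

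Excision, base change and the projection formula now give a filtration of $\mathfrak q_!\mathfrak p^*T_VA$ by shifts of $T_{V_\nu}(\mathfrak q_!\mathfrak p^*A)(\frac{a-a'}2)$. Twisting a sheaf on $\Bun_M$ by $|\det|_E^s$ twists the Weil action on its image under $T_{V_\nu}$ by $\ab^{s(j_1-j_2)}$. So the factor $\delta_P^{1/2}$ absorbs the Tate twist.

For $j=1$, the open stratum is the one where the hyperplane does not contain $\cW_x$, that is, $\nu=(1,0,0)$. The closed stratum is $\nu=(0,0,1)$.
\end{proof}

One can check the signs on the constant sheaf. Its constant term is a shift of $\delta_P^{-1/2}$, so $\eta$ is the sum of the $\ab^{i-(n-1)/2}$ for $0\le i<k$. These are the $k$ top cohomology groups of $\mathbb P^{n-1}$, twisted by $\frac{n-1}2$, and they do come from the open stratum.

The stalk of $T_{V_+}B$ at $\cW=\cO(1/k)$ depends only on the stalk of $B$ at the trivial $\GL_k$-bundle. It is the derived tensor product, over $\GL_k(E)$, of that stalk with the cohomology of the Lubin--Tate tower \cite[IX.3 and IX.7.4]{FS}. After taking duals, Dat's theorem gives the following.

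\begin{thm}[{\cite[Th\'eor\`eme A]{Dat}}]\label{t:Dat}
Let $\delta$ be an irreducible essentially square-integrable representation of $\GL_k(E)$. As a representation of $W_E$, the total cohomology of the stalk of $T_{V_+}i_!\delta$ at $\cO(1/k)$ is a non-zero multiple of the $\ell$-adic parameter of $\delta$. It lies in a single degree.
\end{thm}

The last assertion holds because the total cohomology is indecomposable under $\mathrm{Aut}(\cO(1/k))\times W_E$.

\section{Discrete series of unitary groups}

\subsection{Packets and Euler characteristics}\label{ss:packets}

Let $\varphi$ be discrete, and write $\varphi_j=\theta_j\boxtimes S_{a_j}$. Here $\theta_j=\theta_j^*$ is irreducible, and $S_a$ is the $a$-dimensional irreducible representation of $\mathrm{SL}_2$. The pairs $(\theta_j,a_j)$ are the \emph{blocks} of $\varphi$. For a given $\theta$, their sizes $a$ all have the same parity. Let $\Pi_\varphi$ be the disjoint union of the packets of the two pure inner forms. The map $\pi\mapsto\tau_\pi$ is a bijection $\Pi_\varphi\to\widehat S_\varphi$ \cite{Mok}, \cite[Theorem 1.6.1]{KMSW}. We write $\pi(\varphi,\tau)$ for its inverse.

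We use the following standard facts.
\begin{itemize}
\item A tempered parameter is determined by its semisimplification.
\item For discrete series $\pi,\pi'$ of a unitary group, $\Ext^i(\pi,\pi')=0$ for $i>0$ \cite{Mey}. So a complex of finite length with constituents in $\Pi_\varphi$ is a direct sum of shifts of them.
\item The Euler--Poincar\'e pairing of representations of finite length vanishes if the centre is not compact, or if one argument is properly induced. When the centre is compact, it depends only on the characters at elliptic elements \cite[III.4]{SS}.
\item The conjugation $c$ carries each irreducible representation of a unitary group to its contragredient \cite[Chapter 4]{MVW}.
\end{itemize}
In view of the second and third facts, the main result of \cite{HKW} reads as follows.

\begin{thm}[{\cite[Theorem 1.0.2]{HKW}}]\label{t:HKW}
For $\pi\in\Pi_\varphi(G)$ and $\rho\in\Pi_\varphi(J)$,
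\[
\sum_i(-1)^i\dim\sigma^i_\mu(\pi,\rho)=\dim\Hom_{S_\varphi}(\tau_\pi\tau_\rho,r_\mu).
\]
\end{thm}

\subsection{Jacquet modules}

Consider three \emph{moves}, each leading from a discrete parameter $\varphi^+$ to a discrete parameter $\varphi$ of a smaller group. In each case the semisimplifications satisfy $\lambda^+=\eta\oplus\lambda\oplus\eta^*$.
\begin{enumerate}
\item[(a)] Delete some blocks $(\theta,2)$. Here $\eta$ is the sum of the corresponding $\theta\ab^{1/2}$.
\item[(b)] Replace a block $(\theta,a)$ with $a\ge3$ by $(\theta,a-2)$, provided that the latter is not a block. Here $\eta=\theta\ab^{(a-1)/2}$, and $S_{\varphi^+}=S_\varphi$.
\item[(c)] Delete two blocks $(\theta,1)$ and $(\theta,3)$. Here $\eta=\theta\oplus\theta\ab$.
\end{enumerate}
The \emph{Jacquet module of type} $\eta$ is the summand of the normalized Jacquet module on which $\GL_k(E)$ has semisimple parameter $\eta$. The following is part of M\oe glin's description of discrete series.

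\begin{thm}[{\cite{MT}, \cite{Moe}, \cite[\S3.4]{MR}}]\label{t:Moe}
\begin{enumerate}
\item[i)] If $(\theta,2x+1)$ and $(\theta,2x-1)$ are blocks of $\varphi$, with $x\ge1$, then some member of $\Pi_\varphi$ has a non-zero Jacquet module of type $\theta\ab^{-x+1}\oplus\theta\ab^{-x+2}\oplus\dots\oplus\theta\ab^x$.
\item[ii)] For each move, some member of $\Pi_{\varphi^+}$ has a non-zero Jacquet module of type $\eta$.
\item[iii)] For move (b) and every $\tau$, the Jacquet module of type $\eta$ of $\pi(\varphi^+,\tau)$ is the product of the supercuspidal representation with parameter $\eta$ and of $\pi(\varphi,\tau)$.
\end{enumerate}
\end{thm}

A discrete parameter is \emph{without gaps} if $(\theta,a-2)$ is a block whenever $(\theta,a)$ is a block with $a\ge3$.

\begin{lem}\label{l:moves}
Every discrete parameter is obtained by moves from a parameter without gaps, in such a way that the first move deletes all blocks of size $2$, if there are any.
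\end{lem}

\begin{proof}
Let $t$ be large and even. For each $\theta$ that occurs in $j>0$ blocks, start from the $j+t$ smallest sizes of the right parity. Remove the $t$ smallest blocks, singly by (a) or in pairs by (c), after lowering them by (b). Then lower the remaining $j$ blocks to the required sizes, beginning with the smallest.
\end{proof}

\section{The Kottwitz conjecture at discrete parameters}

\subsection{Notation}

Fix a discrete $\varphi$ with semisimplification $\lambda$. The constituents of $\lambda$ have the form $\theta\ab^y$ with $y\in\frac12\Z$. Write $\cM_{\theta,y}$ for the corresponding bundle on $X$, and $\cV_y$ for the part of $\cV$ of exponent $y$. The hermitian duality gives $\cV_{-y}\simeq\cV_y^\vee$. Put
\[
L=\bigotimes_{y>0}(\det\cV_y)^{\otimes2y},\qquad
f_{\theta,y}=\det\big(N^{2y}:\cM_{\theta,-y}\to\cM_{\theta,y}\big)\quad(y>0).
\]
Then $f=\prod f_{\theta,y}^{2y\dim\theta}$ is a section of $L^2$. The line bundle $L$ acts on $\cC_\lambda$ by an autoequivalence $A\mapsto LA$.

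The \emph{segment} $[z,x]_\theta$ is the indecomposable Frobenius semisimple Weil--Deligne representation with constituents $\theta\ab^z,\theta\ab^{z+1},\dots,\theta\ab^x$. The block $(\theta,2x+1)$ is the segment $[-x,x]_\theta$.

\subsection{Tempered sheaves}

\begin{defn}
An object $A\in\cC_\lambda$ is \emph{tempered in degree} $d$ if $\CT^d_\eta(A)=0$ for all types $\eta$ with $e(\eta)<0$. Let $\cT_\varphi$ be the full subcategory of objects that are tempered in every degree.
\end{defn}

By \eqref{e:dual}, $A$ is tempered in degree $d$ if and only if $\D A$ is tempered in degree $-d$.

\begin{lem}\label{l:shift}
\begin{enumerate}
\item[i)] For $\pi\in\Pi_\varphi$, the sheaf $i_!\pi$ is tempered in degrees $\ge0$.
\item[ii)] If $A$ is tempered in degrees $\ge d$, then $TA$ and $T^\vee A$ are tempered in degrees $\ge d+1$. In particular, all vector bundles on $X$ preserve $\cT_\varphi$.
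\item[iii)] If $A$ is tempered in degrees $\ge d$, then $LA$ is tempered in degrees $\ge d-1$.
\end{enumerate}
\end{lem}

\begin{proof}
i) A subbundle $\cW$ of a basic bundle has degree $\le0$. If its degree is $0$, then $\cW$ and $\cW^\perp/\cW$ are semistable of slope $0$. Now apply Lemma \ref{l:stalk} and Casselman's criterion.

ii) This follows from Proposition \ref{p:filt}, since the standard representation and its dual generate $\Rep(\GL_n)$.

iii) We have $L=\bigotimes L_y$, where $y$ runs over $\frac12\Z_{>0}$ and $L_y$ is the determinant of $\bigoplus_{y'\ge y}\cV_{y'}$. If $j$ is the rank of this sum, then $L_y$ is the part of $\bigwedge^j\cV$ of largest exponent. In Proposition \ref{p:filt}, that exponent can occur in only one graded piece. For that piece, $j_1$ is the dimension of the part of $\eta$ of exponent $\ge y$, and $j_2$ is the dimension of the part of exponent $\le-y$. The sum of $j_1-j_2$ over all $y$ is $2e(\eta)$. Hence $\CT^{d'}_\eta(LA)=0$ whenever $\CT_\eta^{d'-2e(\eta)}(A)=0$. If $e(\eta)<0$, then $2e(\eta)\le-1$.
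\end{proof}

\begin{lem}\label{l:restr}
Let $A,B\in\cC_\lambda$.
\begin{enumerate}
\item[i)] If $A$ is tempered in degree $0$, then $A^\circ$ is a direct sum of shifts of members of $\Pi_\varphi$.
\item[ii)] If $A$ and $\D B$ are tempered in degrees $1,\dots,m$, then the restriction map $\RHom_{\cU_m}(A,B)\to\RHom(A^\circ,B^\circ)$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
i) By Lemma \ref{l:stalk} and Casselman's criterion, the constituents of $A^\circ$ are tempered. They lie over $\lambda$, so they belong to $\Pi_\varphi$.

ii) Let $b\in\cU_m$ be non-basic, and let $\gamma$ be a constituent of $A_b$, with parameter $(\eta_1,\dots,\eta_t,\lambda')$. Every $\cW$ as in Lemma \ref{l:stalk} has degree between $1$ and $m$. Taking for $\cW$ the steps of the Harder--Narasimhan filtration, we get $e(\eta_1)+\dots+e(\eta_i)\ge0$ for all $i$. Therefore $\sum s_ie(\eta_i)\ge0$, with equality only if all $e(\eta_i)$ vanish.

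Suppose that they all vanish. Then $\gamma$ has unitary central character. The other choices of $\cW$ give Casselman's inequalities for all maximal parabolic subgroups of $G_b$, so $\gamma$ is tempered. By Theorem \ref{t:compat}, $\lambda$ is then the semisimplification of a tempered parameter that factors through a proper Levi subgroup. This is impossible, because $\varphi$ is discrete.

So $\sum s_ie(\eta_i)>0$. Let $z$ be the central element of $G_b$ that acts on the part of slope $s$ by $p^{hs}$, for a sufficiently divisible $h>0$. Its eigenvalues on $A_b$ have absolute value $<1$. The same holds for $\D B$, so its eigenvalues on $(\D B)_b^\vee$ have absolute value $>1$. Hence the terms \eqref{e:excision} vanish.
\end{proof}

\begin{prop}\label{p:equiv}
For each $\pi\in\Pi_\varphi$ there is an object $\cF_\pi\in\cT_\varphi$ with $\cF_\pi^\circ=\pi$. Restriction to the basic locus is fully faithful on $\cT_\varphi$, and every object of $\cT_\varphi$ is a finite direct sum of shifts of the $\cF_\pi$.
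\end{prop}

\begin{proof}
By Lemma \ref{l:restr}, only the existence of $\cF_\pi$ needs proof. For $m\ge0$ put $A_m(\pi)=L^mi_!\pi$. This sheaf has quasi-compact support. By Lemma \ref{l:shift} it is tempered in degrees $\ge-m$, so its dual is tempered in degrees $\le m$. Let $\Phi_m(\pi',\pi)$ be the total multiplicity of $\pi'$ in $A_m(\pi)^\circ$. We claim that $\Phi_m$ is a permutation matrix.

The terms \eqref{e:excision} have Euler characteristic zero, because $G_b$ has non-compact centre. Since $L$ is an equivalence, the matrix of \emph{signed} multiplicities is therefore orthogonal. In particular, no row or column of $\Phi_m$ is zero.

Fix $a\ge0$. When $m$ is large, the support of $A_a(\pi')$ lies in $\cU_{m+a}$, and Lemma \ref{l:restr} gives
\[
\Ext^*\big(i_!\pi',A_m(\pi)\big)=\Ext^*\big(A_a(\pi'),A_{m+a}(\pi)\big)=\Ext^*\big(A_a(\pi')^\circ,A_{m+a}(\pi)^\circ\big).
\]
Thus $\Phi_m={}^t\Phi_a\,\Phi_{m+a}$. The case $a=1$ shows that the sum of the entries of $\Phi_m$ is eventually non-increasing, hence eventually constant. For any $a$, the identity then forces every row of $\Phi_a$ to have sum $1$. This proves the claim.

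So for each $m$ there is a shift $B_m$ of some $A_m(\pi')$ with $B_m^\circ=\pi$. By Lemma \ref{l:restr}, the identity of $\pi$ extends to a unique isomorphism $B_m|_{\cU_m}\simeq B_{m+1}|_{\cU_m}$. These restrictions glue to an object $\cF_\pi\in\cC_\lambda$.

The image of any fibre of $\mathfrak q$ lies in $\cU_m$ for $m$ large. Hence any given stalk of $\CT^d_\eta(\cF_\pi)$ agrees with that of $\CT^d_\eta(B_m)$ for all large $m$. It is therefore zero if $e(\eta)<0$.
\end{proof}

\subsection{Multiplicity spaces}

By Proposition \ref{p:equiv}, we can write
\[
T_V\cF_\rho=\bigoplus_{\pi\in\Pi_\varphi}\cF_\pi\boxtimes H_V(\pi,\rho),\qquad H_V(\pi,\rho)=\Ext^*(i_!\pi,T_V\cF_\rho).
\]
The $H_V(\pi,\rho)$ are finite-dimensional graded representations of the Weil group. We omit $V$ when it is the standard representation.

\begin{prop}\label{p:compare}
Let $\pi\in\Pi_\varphi(G)$ and $\rho\in\Pi_\varphi(J)$. There is an equivariant map $H_{r_\mu}(\pi,\rho)\to\sigma^*_\mu(\pi,\rho)$, and the two sides have the same class in the Grothendieck group of $W_{E_\mu}$. The map is an isomorphism if $r_\mu$ is the standard representation or its dual.
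\end{prop}

\begin{proof}
By \eqref{e:sht}, the morphism $\cF_\rho\to i_*\rho$ induces such a map. Put $A=T_{r_\mu^\vee}i_!\pi$, a sheaf with quasi-compact support. By adjunction, the map is the restriction $\RHom(A,\cF_\rho)\to\RHom(A^\circ,\rho)$, so its fibre is filtered by the terms \eqref{e:excision}. Each irreducible constituent of $A_b$ under $G_b\times W_{E_\mu}$ is a product $\gamma\boxtimes\xi$. It contributes zero to the Grothendieck group, because the Euler--Poincar\'e pairing of $G_b$ vanishes.

If $r_\mu$ is the standard representation or its dual, then $A$ is tempered in degrees $\ge1$ by Lemma \ref{l:shift}. So Lemma \ref{l:restr} applies.
\end{proof}

\begin{prop}\label{p:H}
\begin{enumerate}
\item[i)] The Euler characteristic of $H(\pi,\rho)$ is $\dim\varphi_j$ if $\tau_\pi\tau_\rho=\tau_j$. In particular, the graph on $\Pi_\varphi$ defined by $H(\pi,\rho)\ne0$ is connected.
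\item[ii)] $H(\pi,\rho)\simeq H(\pi,\rho)^*$, where the dual reverses the grading.
\end{enumerate}
\end{prop}

\begin{proof}
Part i) follows from Proposition \ref{p:compare} and Theorem \ref{t:HKW}.

For ii), let $c$ act on $\Bun_n$ by conjugating hermitian bundles. It preserves the degrees of subbundles and replaces a type $\eta$ by $\eta^c$. On the basic locus it sends $\pi$ to $\pi^\vee$. Hence $\D c^*$ preserves $\cT_\varphi$ and fixes each $\cF_\pi$.

Both projections of the Hecke correspondence are smooth and proper. So $T\D A\simeq\D TA$, where $W_E$ acts on the right side by the contragredient action \cite[IX.2.2]{FS}. The functor $c^*$ commutes with $T$ up to conjugation of the action of $W_E$, since it exchanges the two points at which the bundle is modified. It remains to apply $\D c^*$ to the decomposition of $T\cF_\rho$.
\end{proof}

We do not yet know the monodromy on $H(\pi,\rho)$. The next lemma shows that it is governed by a single Weil--Deligne representation. We say that a segment \emph{occurs} in a representation if it is a direct summand of the Frobenius semisimplification.

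\begin{lem}\label{l:support}
There is a direct sum of segments $\varphi_0$, with semisimplification $\lambda$, that has the following properties.
\begin{enumerate}
\item[i)] A segment occurs in $\varphi_0$ if and only if it occurs in some $H(\pi,\rho)$.
\item[ii)] If a segment occurs exactly once in $\varphi_0$, then for each $\rho$ it occurs in $H(\pi,\rho)$ for exactly one $\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition \ref{p:equiv}, the exact linear endofunctors of $\cT_\varphi$ are the $\Pi_\varphi\times\Pi_\varphi$ matrices of finite-dimensional graded vector spaces. They form a semisimple abelian monoidal category $\mathcal A$.

Let $Y$ be the stack of families of vector spaces $M_\xi$, of the same ranks as the $\cM_\xi$, with maps $N:M_\xi\to M_{\xi\ab}$. It is the quotient of a vector space by a product of general linear groups. Its finitely many points are the sums of segments with semisimplification $\lambda$. The bundles $\cM_\xi$ define a map $X\to Y$, and hence a monoidal functor $\Psi$ from vector bundles on $Y$ to $\mathcal A$. Vector bundles are projective and generate the coherent sheaves on $Y$. So $\Psi$ extends to a right exact monoidal functor on coherent sheaves.

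For a closed substack $Z$, the object $\Psi(\cO_Z)$ is a quotient of the unit. It is thus the projector onto a subset of $\Pi_\varphi$. It commutes with $T$, so it is $0$ or $1$ by Proposition \ref{p:H} i). Choose $Z$ minimal with $\Psi(\cO_Z)=1$.

Let $I\subset\cO_Z$ be a non-zero ideal. By minimality, $\epsilon:\Psi(I)\to1$ is onto, so it has a section $s$. The two multiplication maps $I\otimes I\to I$ agree. Composing their images under $\Psi$ with $s\otimes1$ gives $s\epsilon=1$. Thus $\epsilon$ is an isomorphism. In particular, a product of non-zero ideals is non-zero, and $Z$ is the reduced closure of a point $\varphi_0$.

Let $\mathcal G\to\mathcal G'$ be a map of coherent sheaves on $Z$ that is an isomorphism at $\varphi_0$. Its kernel and cokernel are killed by a non-zero ideal $I$. So $\Psi$ kills the kernel, and the map from $I\otimes\mathcal G'$ to the image provides an inverse of $\Psi(\mathcal G)\to\Psi(\mathcal G')$. Hence $\Psi$ factors through a right exact monoidal functor on $\Rep(\mathrm{Aut}\,\varphi_0)$. This functor commutes with duals, so it is exact.

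The multiplicity space of $[z,x]_\theta$ is the subquotient
\[
(\ker N\cap\operatorname{im}N^{x-z})/(\ker N\cap\operatorname{im}N^{x-z+1})
\]
of $M_{\theta,x}$. For $\varphi_0$ it is a representation $W$ of $\mathrm{Aut}\,\varphi_0$. By exactness, $\Psi(W)$ is the matrix of the multiplicity spaces of this segment in the $H(\pi,\rho)$. If $W\ne0$, then $\Psi(W)\neq0$, since the unit is a quotient of $W\otimes W^\vee$. If $\dim W=1$, then $\Psi(W)$ is invertible, so it has one non-zero entry in each column.
\end{proof}

\subsection{Determination of the monodromy in a particular case}

\begin{lem}\label{l:segment}
Let $(\theta,2x+1)$ and $(\theta,2x-1)$ be blocks of $\varphi$, with $x\ge1$. Suppose that $f_{\theta,x+1}$ acts invertibly on $\cT_\varphi$. Then some segment $[z,x]_\theta$ with $z\le-x+1$ occurs in $\varphi_0$.
\end{lem}

\begin{proof}
Let $\eta$ be the semisimplification of $[-x+1,x]_\theta$, let $k=\dim\eta$, and let $\delta$ be the essentially square-integrable representation of $\GL_k(E)$ attached to this segment. By Theorem \ref{t:Moe} i), some $\rho\in\Pi_\varphi$ has a non-zero Jacquet module of type $\eta$. Let $b'$ be the corresponding basic point of $\Bun_{n-2k}$.

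In every constituent of this Jacquet module, the $\GL_k(E)$-factor is $\delta$. Indeed, by the Langlands classification, any other factor embeds in an induced representation whose first term is attached to $[-x+1,z]_\theta$ with $z\le x-1$. That segment has $e\le0$, which contradicts the square-integrability of $\rho$.

By Proposition \ref{p:filt}, the sheaf $C=\CT^1_\eta(T\cF_\rho)$ has a filtration with graded pieces, up to shift,
\[
C_+=T_{V_+}\CT^0_\eta(\cF_\rho),\qquad C_0=T_{V_0}\CT^1_\eta(\cF_\rho),\qquad C_-=T_{V_-}\CT^2_\eta(\cF_\rho),
\]
where $C_+$ is the subobject. Write $h(-)$ for the total cohomology of the stalk at $(\cO(1/k),b')$, and $h(-)_y$ for its $\theta\ab^y$-part. Only $y\in[-x+1,x]$ can occur in $C_+$, and only $y\in[-x,x-1]$ in $C_-$. By Theorem \ref{t:Dat} and d\'evissage, $N^{2x-1}:h(C_+)_{-x+1}\to h(C_+)_x$ is a non-zero bijection.

We claim that $h(C_+)_x\to h(C)_x$ is injective. The exponents $\pm(x+1)$ occur only in $C_0$. So the hypothesis implies that $N^{2x+2}$ is bijective between these two parts, on every stalk of $C_0$. For the parameter $\lambda'$, the three bundles of exponents $-x-1$, $x$ and $x+1$ have the same rank, namely the number of blocks $(\theta,a)$ with $a>2x+1$. Lemma \ref{l:det}, applied on $\Bun_M$ to $\CT^1_\eta(\cF_\rho)$, shows that
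\[
N^{2x+1}:h(C_0)_{-x-1}\longrightarrow h(C_0)_x
\]
is bijective. For $y=-x-1$ and $y=x$ we have $h(C/C_+)_y=h(C_0)_y$. Since $h(C)_{-x-1}\to h(C/C_+)_{-x-1}$ is bijective, it follows that $h(C)_x\to h(C/C_+)_x$ is surjective. The long exact sequence gives the claim.

Thus $h(C)_{-x+1}$ contains a vector $v$ with $N^{2x-1}v\ne0$ and $N^{2x}v=0$. But $h(C)$ is a direct sum of copies of the representations $H(\pi,\rho)$. Decompose it into segments. Some component of $v$ has the same two properties, and the segment containing it has the required form.
\end{proof}

\begin{prop}\label{p:nogaps}
If $\varphi$ is without gaps, then $f_{\theta,y}$ acts invertibly on $\cT_\varphi$ for all $\theta$ and all $y\ge1$.
\end{prop}

\begin{proof}
Fix $\theta$. We show that its blocks can be divided into groups, each of which accounts for one of the following summands of $\varphi_0$:
\begin{enumerate}
\item[(1)] $[-x,x]_\theta$, for a block of size $2x+1$;
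\item[(2)] $[-x+1,x]_\theta\oplus[-x,x-1]_\theta$, for two blocks of sizes $2x+1$ and $2x-1$, with $x\ge1$;
\item[(3)] $[\frac12,\frac12]_\theta\oplus[-\frac12,-\frac12]_\theta$, for the block of size $2$.
\end{enumerate}
We go down from the largest block. Suppose that exactly the blocks of size $>2x+1$ are accounted for. The segments found so far contain the interval $[-x-1,x+1]$, and all the others lie in $[-x,x]$. By Lemma \ref{l:support} i), $f_{\theta,x+1}$ acts invertibly on $\cT_\varphi$.

If $x\ge1$, Lemma \ref{l:segment} gives $[-x,x]_\theta$ or $[-x+1,x]_\theta$. In the second case $[-x,x-1]_\theta$ also occurs, by Proposition \ref{p:H} ii). If $x$ is $0$ or $\frac12$, only one block remains, and we are in case (1) or (3). This completes the division.

All these segments are distinct. Fix $\rho$. By Lemma \ref{l:support} ii), each segment occurs in $H(\pi,\rho)$ for a single $\pi$. By Proposition \ref{p:H} ii), the two segments in (2) or (3) give the same $\pi$. So the number of $\pi$ with $H(\pi,\rho)\ne0$ is at most $r$ minus the number of groups of type (2). By Proposition \ref{p:H} i), it is at least $r$. Hence type (2) does not occur. On summands of types (1) and (3), $N^{2y}$ is bijective from exponent $-y$ to exponent $y$ for all $y\ge1$.
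\end{proof}

\subsection{Proof of the main theorems}

We first compute the Hecke operators on the sheaves $\cF_\rho$.

\begin{thm}\label{t:eigen}
For every discrete $\varphi$, every $\mu$ and all $\pi,\rho\in\Pi_\varphi$, the representation $H_{r_\mu}(\pi,\rho)$ of $W_{E_\mu}$ is isomorphic to $\Hom_{S_\varphi}(\tau_\pi\tau_\rho,r_\mu\circ\varphi)$, placed in degree $0$.
\end{thm}

This occupies the first three steps below. The fourth deduces Theorems A and B.

\medskip
\noindent\textbf{Step 1: The section $f$ acts invertibly on $\cT_\varphi$.}

\begin{lem}\label{l:pure}
Let $A\in\cC_\lambda$ be non-zero. Suppose that $f_{\theta,y}$ acts invertibly on $A$ for each block $(\theta,2y+1)$ with $y>0$. Then $A\in\cT_\varphi$, and $f$ acts invertibly on all of $\cT_\varphi$.
\end{lem}

\begin{proof}
If $(\theta,2y+1)$ is not a block, the bundles $\cM_{\theta,\pm y}$ and $\cM_{\theta,\pm(y+1)}$ have the same rank, so $f_{\theta,y}$ divides $f_{\theta,y+1}$. By Lemma \ref{l:det} and descending induction on $y$, the map $f:A\to L^2A$ is an isomorphism.

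Fix a stalk of $\CT^d_\eta(A)$ with $e(\eta)<0$. Let $A'$ be the extension by zero of $A|_{\cU_m}$, with $m$ so large that $A'\to A$ induces an isomorphism on this stalk. For every $a\ge0$, the map $A'\to A\simeq L^{2a}A$ factors through $L^{2a}A'$. The sheaf $A'$ is tempered in degrees $>m$, because its constant terms vanish there. So $L^{2a}A'$ is tempered in degree $d$ for $a$ large. Hence the stalk is zero, and $A\in\cT_\varphi$.

The objects on which $f$ is invertible are stable under $T$ and under taking direct summands. They include some $\cF_\pi$, hence all of them by Proposition \ref{p:H} i).
\end{proof}

Let $\varphi$ be obtained from $\varphi^+$ by a move, with associated $\eta$ of dimension $k$. Choose a compact open subgroup $K\subset\GL_k(E)$ that has fixed vectors in every irreducible representation with semisimple parameter $\eta$. Define $\Jac:\cC_{\lambda^+}\to\cC_\lambda$ by restricting $\CT^0_\eta$ to the locus where $\cW$ is trivial, and taking $K$-invariants. By Lemma \ref{l:stalk}, $\Jac(A)^\circ$ is given by the $K$-invariants in the Jacquet module of type $\eta$ of $A^\circ$.

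By Proposition \ref{p:filt}, there is a $W_E$-equivariant diagram
\begin{equation}\label{e:zigzag}
\Jac(TA)\longleftarrow B\longrightarrow T\Jac(A),
\end{equation}
up to shift, in which both maps are isomorphisms on the $\xi$-parts for all $\xi$ not in $\eta\oplus\eta^*$. If $(\theta,2y+1)$ is a block of $\varphi$, then neither of $\theta\ab^{\pm y}$ occurs in $\eta\oplus\eta^*$, for any of the three moves. So if $f_{\theta,y}$ is invertible on $A$, it is invertible on $\Jac(A)$.

By Theorem \ref{t:Moe} ii), $\Jac$ is non-zero on $\cT_{\varphi^+}$. Lemma \ref{l:pure} now gives the following. If $f_{\theta,y}$ is invertible on $\cT_{\varphi^+}$ for every block $(\theta,2y+1)$ of $\varphi$ with $y>0$, then $f$ is invertible on $\cT_\varphi$, and $\Jac$ maps $\cT_{\varphi^+}$ to $\cT_\varphi$.

Apply this along the moves of Lemma \ref{l:moves}. Proposition \ref{p:nogaps} starts the induction, because the first move removes all blocks with $y=\frac12$. We conclude that $f$ acts invertibly on $\cT_\varphi$ for every discrete $\varphi$.

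\medskip
\noindent\textbf{Step 2: The action of $\Rep(S_\varphi)$.}

Let $X'\subset X$ be the locally closed substack defined by $\mathfrak m=0$ and $f\ne0$. A point of $X'$ is a parameter with semisimplification $\lambda$ for which all the maps $N^{2y}$ are bijective. Its Frobenius semisimplification is therefore $\varphi$. The unipotent part of Frobenius lies in the finite group $S_\varphi$, so it is trivial. Thus $\varphi$ is the only point of $X'$.

We have $H^0(W_F,\mathrm{ad}\,\varphi)=0$, since $S_\varphi$ is finite. We have $H^2(W_F,\mathrm{ad}\,\varphi)=0$ by local duality, since the kernel of $N$ has exponents $\ge0$. The Euler characteristic is zero, so the tangent space $H^1$ vanishes too. Hence $X'$ is reduced, and $X'=BS_\varphi$.

For vector bundles $\mathcal P$ and $\mathcal Q$ on $X$,
\[
\Hom_{X'}(\mathcal P,\mathcal Q)=\varinjlim_a\Hom_X(\mathcal P,\mathcal Q\otimes L^{2a})/\mathfrak m ,
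\]
where the transition maps are given by $f$. On $\cT_\varphi$ the section $f$ is invertible by Step 1, and $\mathfrak m$ acts by zero because $\mathrm{End}(\cF_\pi)=\Lambda$. So the action on $\cT_\varphi$ factors through a monoidal action $*$ of $\Rep(S_\varphi)$. Equivariantly for the Weil group, we obtain
\begin{equation}\label{e:action}
T_V\cF_\rho=\bigoplus_{\tau\in\widehat S_\varphi}(\tau*\cF_\rho)\boxtimes\Hom_{S_\varphi}(\tau,V\circ\varphi).
\end{equation}

\medskip
\noindent\textbf{Step 3: Identification of the labels.}

Each $\tau_i$ acts by an autoequivalence, so $\tau_i*\cF_\rho=\cF_{\pi_i}[d_i]$ for some $\pi_i\in\Pi_\varphi$ and $d_i\in\Z$. Thus
\[
T\cF_\rho=\bigoplus_{i=1}^r\cF_{\pi_i}[d_i]\boxtimes\varphi_i .
\]
By Proposition \ref{p:H} i), the $r$ representations $\pi(\varphi,\tau_j\tau_\rho)$ all occur among $\pi_1,\dots,\pi_r$. So the $\pi_i$ are distinct, and $H(\pi_i,\rho)=\varphi_i[d_i]$. Proposition \ref{p:H} ii) gives $d_i=0$. We have shown the following, for every discrete parameter:
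\begin{equation}\label{e:dim}
\text{if }\tau_\pi\tau_\rho=\tau_j,\text{ then }H(\pi,\rho)\simeq\varphi_i\text{ for some }i\text{ with }\dim\varphi_i=\dim\varphi_j.
\end{equation}

We must show that $i=j$. This is clear if $\theta_i=\theta_j$, so suppose that $\theta_i\ne\theta_j$. Let $\varphi^+$ be obtained from $\varphi$ by adding $2n$ to the size of every block $(\theta_j,a)$. Let $\pi^+,\rho^+\in\Pi_{\varphi^+}$ have the same labels as $\pi,\rho$.

We can return from $\varphi^+$ to $\varphi$ by moves (b) that involve only $\theta_j$. By Step 1 and Theorem \ref{t:Moe} iii), the functor $\Jac$ of each move sends the tempered sheaf with label $\tau$ to a fixed non-zero multiple of the tempered sheaf with label $\tau$. By \eqref{e:zigzag}, the constituents $\theta_i\ab^y$ of $H(\pi,\rho)$ therefore also occur in $H(\pi^+,\rho^+)$.

By \eqref{e:dim} for $\varphi^+$, the representation $H(\pi^+,\rho^+)$ is then a block $(\theta_i,a)$ of dimension $\dim\varphi^+_j>n$. But the blocks $(\theta_i,a)$ of $\varphi^+$ are blocks of $\varphi$, and have dimension $\le n$. This is a contradiction.

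Hence $\tau_i*\cF_\rho=\cF_{\pi(\varphi,\tau_i\tau_\rho)}$. The $\tau_i$ generate $\widehat S_\varphi$, so the same formula holds for every $\tau$. Together with \eqref{e:action}, this proves Theorem \ref{t:eigen}.

\medskip
\noindent\textbf{Step 4: End of the proof.}

By \eqref{e:sht}, all constituents of $R\Gamma_\mu[\rho]$ lie over $\lambda$. If $\sigma^*_\mu(\pi,\rho)\ne0$, then $\pi$ has the same cuspidal support as one of them, so $\pi$ lies over $\lambda$. If $\pi$ is also tempered, then $\pi\in\Pi_\varphi(G)$. The rest of Theorem A, and the displayed formula of Theorem B, follow from Theorem \ref{t:eigen} and Proposition \ref{p:compare}.

By the Langlands classification, an irreducible representation of $G$ over $\lambda$ is an integral combination of members of $\Pi_\varphi(G)$ and of properly induced representations. By \S\ref{ss:packets}, the coefficient of $\pi\in\Pi_\varphi(G)$ is the Euler--Poincar\'e pairing with $\pi$. So the displayed formula of Theorem B gives the conjecture. \qed

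\section{Appendix}

\subsection{The PEL towers}\label{ss:GU}

Consider the Rapoport--Zink data of \cite{Ng}. Here $E/\Q_p$ is unramified, of any even degree, $n$ is odd, and the signature is $(1,n-1),(0,n),\dots,(0,n)$. Let $\widetilde G$ and $\widetilde J$ be the unitary similitude groups over $\Q_p$, and let $Z$ be their centre. The generic fibres form a tower of local shtukas \cite[24.3]{SW}.

The map $\Res_{F/\Q_p}G\times Z\to\widetilde G$ has kernel $C=\Res_{F/\Q_p}U_1$. It is surjective on $\Q_p$-points, since every similitude factor is a norm when $n$ is odd. The same holds for $\widetilde J$. As in \cite{Ng}, a discrete packet of these groups is given by a packet $\Pi_\varphi$ and a compatible central character $\omega$.

Lift the cocharacter $\tilde\mu$ to $(\mu,\mu_Z)$, where $\mu$ is $(1,0,\dots,0)$ at one embedding and trivial at the others. At infinite level, the tower of the product group is a $C(\Q_p)$-torsor over that of $\widetilde G$, because both are torsors over the same period domain. The tower of $(\Res_{F/\Q_p}G,\mu)$ is that of $(G,\mu)$ over $F$ \cite[IX.6.3]{FS}. The tower of $Z$ is described by class field theory. Since $C(\Q_p)$ is compact, the K\"unneth formula gives
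\[
R\Gamma_{\tilde\mu}[\rho\boxtimes\omega]\simeq\big(R\Gamma_\mu[\rho]\boxtimes\omega\big)\otimes(r_{\mu_Z}\circ\varphi_\omega),
\]
where $\varphi_\omega$ is the parameter of $\omega$.

Theorem A therefore holds for these towers, with $\Ext$ groups taken among representations with central character $\omega$, and with $r_{\tilde\mu}=r_\mu\otimes r_{\mu_Z}$. For supercuspidal $\pi$ and $\rho$ it describes each group $\Hom_{\widetilde J}(H^i_c(\Lambda(n-1)),\rho\boxtimes\omega)_{\rm cusp}$. The factor $\ab^{-(n-1)/2}$ in \cite{Ng} is the difference between the twists $(n-1)$ and $(\frac{n-1}2)$.

\subsection{Failure of concentration for a general cocharacter}\label{ss:ex}

Take $n=2$, $\varphi=1\boxtimes S_2$ and $\mu=(3,0)$. Let $G$ be quasi-split, so that $J$ is anisotropic. Let $\pi$ be the Steinberg representation and $\rho$ the trivial one. We show that $\sigma^{-2}_\mu(\pi,\rho)\ne0$.

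Here $\cV=L\oplus L^{-1}$, so $L^3$ is a summand of $T_{r_\mu}$. The constant sheaf $\Lambda$ lies in $\cC_\lambda$ and is self-dual. The cohomology of $\mathbb P^1$ shows that $L\Lambda=\Lambda[1]$. At a non-basic point $b$, the character $\Lambda_b^\vee$ has parameter $\eta=\ab^{1/2}$.

By Proposition \ref{p:filt}, $\CT^d_\eta(L^{-1}A)$ vanishes whenever $\CT^{d+1}_\eta(A)$ does. So $\eta$ occurs in no non-basic stalk of $L^{-3}i_!\pi$, and the terms \eqref{e:excision} vanish for the pair $(L^{-3}i_!\pi,\Lambda)$. Therefore
\[
\RHom(i_!\pi,L^3i_*\rho)=\RHom(i_!\pi,L^3\Lambda)=\RHom_G(\pi,1)[3].
\]
Since $\Ext^1_G(\pi,1)\ne0$, this complex has cohomology in degree $-2$.

\begin{thebibliography}{KMSW14}

\bibitem[BMHN22]{BMHN} A. Bertoloni Meli, L. Hamann and K. H. Nguyen, \emph{Compatibility of the Fargues--Scholze correspondence for unitary groups}, arXiv:2207.13193.

\bibitem[BMK26]{BMK} A. Bertoloni Meli and T. Koshikawa, \emph{Cuspidal sheaves on the stack of $L$-parameters}, arXiv:2611.00220.

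\bibitem[BMN21]{BMN} A. Bertoloni Meli and K. H. Nguyen, \emph{The Kottwitz conjecture for unitary PEL-type Rapoport--Zink spaces}, arXiv:2104.05912.

\bibitem[Boy09]{Boy} P. Boyer, \emph{Monodromie du faisceau pervers des cycles \'evanescents de quelques vari\'et\'es de Shimura simples}, Invent. Math. 177 (2009).

\bibitem[Dat07]{Dat} J.-F. Dat, \emph{Th\'eorie de Lubin--Tate non-ab\'elienne et repr\'esentations elliptiques}, Invent. Math. 169 (2007).

\bibitem[DHKZ26]{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem[Far04]{Far04} L. Fargues, \emph{Cohomologie des espaces de modules de groupes $p$-divisibles et correspondances de Langlands locales}, Ast\'erisque 291 (2004).

\bibitem[Far16]{Far16} L. Fargues, \emph{Geometrization of the local Langlands correspondence: an overview}, arXiv preprint (2016).

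\bibitem[FS21]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GGP12]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

\bibitem[GHM94]{GHM} M. Goresky, G. Harder and R. MacPherson, \emph{Weighted cohomology}, Invent. Math. 116 (1994).

\bibitem[Ham21]{Ham1} L. Hamann, \emph{Compatibility of the Fargues--Scholze and Gan--Takeda local Langlands}, arXiv:2109.01210.

\bibitem[Ham22]{Ham2} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.

\bibitem[Han21]{Han} D. Hansen, \emph{On the supercuspidal cohomology of basic local Shimura varieties}, preprint.

\bibitem[HHS24]{HHS} L. Hamann, D. Hansen and P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.

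\bibitem[HI24]{HI} L. Hamann and N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, arXiv preprint (2024).

\bibitem[HKW22]{HKW} D. Hansen, T. Kaletha and J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).

\bibitem[HL23]{HL} L. Hamann and S. Y. Lee, \emph{Torsion vanishing for some Shimura varieties}, with an appendix by D. Hansen, arXiv preprint (2023).

\bibitem[HT01]{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151 (2001).

\bibitem[KMSW14]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin and P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv preprint (2014).

\bibitem[Mey06]{Mey} R. Meyer, \emph{Homological algebra for Schwartz algebras of reductive $p$-adic groups}, in Noncommutative geometry and number theory, Aspects Math. E37 (2006).

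\bibitem[M\oe07]{Moe} C. M\oe glin, \emph{Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. 233 (2007).

\bibitem[Mok15]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[MR18]{MR} C. M\oe glin and D. Renard, \emph{Sur les paquets d'Arthur des groupes classiques et unitaires non quasi-d\'eploy\'es}, arXiv:1803.07662.

\bibitem[MT02]{MT} C. M\oe glin and M. Tadi\'c, \emph{Construction of discrete series for classical $p$-adic groups}, J. Amer. Math. Soc. 15 (2002).

\bibitem[MVW87]{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291 (1987).

\bibitem[Ngu19]{Ng} K. H. Nguyen, \emph{Un cas PEL de la conjecture de Kottwitz}, arXiv preprint (2019).

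\bibitem[Pen25]{Peng} H. Peng, \emph{Fargues--Scholze correspondence and endoscopic classification for special orthogonal and unitary groups}, arXiv:2503.04623.

\bibitem[Rap95]{Rap} M. Rapoport, \emph{Non-Archimedean period domains}, Proc. ICM Z\"urich 1994, Birkh\"auser (1995).

\bibitem[Sch25]{Sch} P. Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv preprint (2025).

\bibitem[Shi12]{Shin} S. W. Shin, \emph{On the cohomology of Rapoport--Zink spaces of EL-type}, Amer. J. Math. 134 (2012).

\bibitem[ShW26]{ShWu} X. Shen and P. Wu, \emph{On $p$-adic uniformization of Shimura varieties}, arXiv:2611.40550.

\bibitem[SS97]{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

\bibitem[SW20]{SW} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207 (2020).

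\end{thebibliography}
\end{document}
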